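\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\curl}{\nabla\wedge}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Broadband Passive Cloaking]{Broadband Passive Cloaking for the Full Maxwell Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that approximate electromagnetic cloaking over an arbitrarily wide frequency band is compatible with passivity and with the speed of light. Given a ball of radius $a$, a frequency $\omega_*$ and $0<\delta<1$, we construct a cloak with the permittivity and permeability of vacuum and a bounded scalar conductivity. Whatever passive medium fills the ball, the scattering matrix is within $\delta$ of the identity in operator norm at every frequency in $(0,\omega_*]$. The cloak has radius at most $C(\delta)(a+\omega_*a^2)$. Conversely, every passive causal cloak with this property has radius at least $c(\delta)(a+\omega_*a^2)$. Thus causality does not limit the bandwidth in this norm. It forces the cloak to extend to the Fraunhofer distance of the object.
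\end{abstract}

\section{Introduction and statement of the main result}

Transformation optics \cite{GLU,Leo,PSS} produces media that guide electromagnetic (EM) waves around a region. The ideal media are singular \cite{GKLU}, and much of the mathematical theory is about replacing them by regular ones \cite{AKLLY,BL,BLZ,KOVW}. These regular media still carry waves faster than vacuum does, so a real material can imitate them only near isolated frequencies. We ask whether an object many wavelengths across can be hidden over a wide band, from all directions, by a medium that needs no power and respects the speed of light.

The speed of light is normalized to $1$. Let $B_r\subset\R^3$ be the ball of radius $r$ about the origin, and put
\[
D=B_a,\qquad \Omega=B_R,\qquad G=\Omega\backslash\overline D\qquad(0<a<R).
\]
The medium in $G$ is the \emph{cloak}, and the medium in $D$ is the \emph{content}. For $u=(E,H)$ let $Mu=(i\curl H,-i\curl E)$. This operator is self-adjoint in $L^2(\R^3;\C^6)$. We write Maxwell's equations at the frequency $z$ as
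\begin{equation}\label{eq:Maxwell}
Mu=Z(x,z)u,\qquad Z(x,z)=zI\ \text{ for }x\notin\Omega .
\end{equation}
A medium with permittivity $\varepsilon$, permeability $\mu$ and conductivity $\sigma$ has $Z=\operatorname{diag}(z\varepsilon+i\sigma,z\mu)$. In general, $Z$ is a holomorphic function of $z$ in the upper half-plane with values in $L^\infty(\R^3;\C^{6\times6})$. We call the medium \emph{passive} if, for some $c>0$,
\begin{equation}\label{eq:passive}
\im Z(x,z):=\frac{Z-Z^*}{2i}\geq c\,(\im z)\,I ,
\end{equation}
and \emph{causal} if this holds with $c=1$. Causal media transmit no signal faster than light. They include all dispersive media without gain that satisfy the Kramers--Kronig relations and reduce to vacuum at infinite frequency. Every regular medium in the sense of \cite{BL} is passive, and it is causal exactly when $\varepsilon\geq I$ and $\mu\geq I$.

Let $\cH\subset L^2(\mathbb S^2;\C^6)$ consist of the functions $g=(p,\theta\wedge p)$ with $p(\theta)\cdot\theta=0$. The incident fields are the Herglotz waves
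\[
W(z)g(x)=\frac z{2\pi}\int_{\mathbb S^2}e^{izx\cdot\theta}g(\theta)\,d\theta,\qquad g\in\cH .
\]
For $\im z>0$ the operator $M-Z$ is invertible by \eqref{eq:passive}. So \eqref{eq:Maxwell} has a unique solution $u=W(z)g+u^s$ with $u^s\in L^2$. The \emph{scattering matrix} and the \emph{visibility} are
\begin{equation}\label{eq:S}
\begin{split}
S(z)g&=g+iW(\bar z)^*(M-z)u^s,\\
\cV(\omega)&=\sup_{\|g\|=1}\ \limsup_{y\downarrow0}\|S(\omega+iy)g-g\|,\qquad\omega>0 .
\end{split}
\end{equation}
Here the adjoint acts on the compactly supported function $(M-z)u^s=(Z-z)u$. When the limiting absorption principle holds, $S(\omega)$ is the usual scattering matrix:
\[
u(r\theta)\sim\frac1{ir}\Big(e^{i\omega r}(S(\omega)g)(\theta)-e^{-i\omega r}g(-\theta)\Big),\qquad r\to\infty .
\]
Then $\cV(\omega)=\|S(\omega)-I\|$, and $\cV(\omega)^2$ is the largest ratio of scattered power to incoming power over all illuminations.

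Our main result is the following.

\begin{thm}\label{thm:main}
Let $a>0$, $\omega_*>0$ and $0<\delta<1$.

\emph{(i)} There are a radius
\[
R\leq \exp(C\delta^{-5})\,(a+\omega_*a^2),
\]
where $C$ is an absolute constant, and a scalar function $0\leq\sigma\in L^\infty(G)$, such that the cloak $(G;\varepsilon=I,\mu=I,\sigma)$ satisfies
\[
\cV(\omega)\leq\delta\qquad\text{for all }0<\omega\leq\omega_*
\]
and for every passive content. The function $\sigma$ depends neither on $\omega$ nor on the content.

\emph{(ii)} Suppose that a causal cloak in $G$, with the content $\varepsilon=4I$, $\mu=I$, $\sigma=0$, satisfies $\cV(\omega)\leq\delta$ for $\omega_*/2\leq\omega\leq\omega_*$. Then
\[
R\geq c(\delta)\,(a+\omega_*a^2),
\]
where $c(\delta)>0$ depends only on $\delta$.
\end{thm}

We comment on the meaning and the scope of the theorem.

There is no restriction on $\omega_*a$, and the band reaches down to zero frequency. The cloak consists of vacuum and Ohmic conductors, so it is causal, isotropic and non-magnetic. The estimate covers beams focused on the object and, by superposition, pulses with spectrum in the band. It cannot be obtained by absorption, since one completely absorbed mode gives $\cV\geq1$. Together, the two parts determine the smallest possible radius up to a factor depending only on $\delta$.

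As in \cite{BL}, invisibility is measured by an operator norm, although here in the far field. We do not claim that the total cross section is small. That quantity is a sum over all modes, and our cloak replaces a strong disturbance of a few modes by a weak disturbance of very many. The corresponding question for the cross section is left open, as is the best dependence on $\delta$. The conductivity is large and finely structured, and it is not offered as a practical design.

Bao and Liu \cite{BL} showed that blowing up a region of size $\rho$ and adding a conducting layer hides arbitrary contents to order $\rho^3$ at a fixed frequency. Active contents and higher orders were treated in \cite{BLZ,AKLLY}. Estimates over a band or in the time domain are proved in \cite{CHV,NT}. They use media that keep the transformed tensors at infinite frequency, and such media are not causal in the above sense.

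For causal media the general results have been negative. Perfect cloaking on a band is impossible \cite{PSS,Mil}, and the extinction integrated over all wavelengths cannot be reduced \cite{MA1}. Hashemi et al.\ \cite{H1} asked how causality forces the bandwidth to scale with the diameter. In \cite{H2} the two were found to be inversely proportional for transformation cloaks that are rescaled with the object. Other limits come from group delay \cite{CB}, from circuit theory \cite{MA2} and from numerical duality bounds \cite{Str}. Rigorous quasistatic bounds are due to Cassier, Milton and Welters \cite{CM,CMW}. See \cite{MM} for a recent survey. Part (ii) is a quantitative form of the path-length argument of \cite{PSS,Mil,CB}. In our norm, it gives the law $\omega_*\lesssim1/a$ for every causal cloak with $R/a$ bounded. Part (i) shows that this law disappears when $R$ is free. We know of no earlier construction of a causal cloak with arbitrarily small visibility on an arbitrary bounded band.

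The mechanism is as follows. Cables run along the diameters of a large ball and bend around $D$. Each cable is weakly coupled to the field in one dyadic shell $|x|\sim R_k$. Consider a multipole of order $l$.
\begin{itemize}
\item If $l^2\ll\omega R_k$, the wave keeps in phase with the cables. They take a small fraction of its energy on the way in and return it on the way out.
\item If $l^2\gg\omega R_k$, the wave slips out of phase and ignores the cables.
\end{itemize}
An error arises only when $l^2\sim\omega R_k$. Thus each multipole, at each frequency, is disturbed by a bounded number of shells. The multipoles that would reach $D$ are drained by nearly all the shells. With many weak shells, both the error and the field near $D$ are small.

The exchange of energy is that of a directional coupler \cite{SEM}. Transmission lines were used in \cite{Ali} to cloak objects that fit inside their mesh. Nonlocal responses produced by thin inclusions appear in \cite{CES,MS}. Our proofs do not rely on the results of these papers.

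Section 2 proves Theorem~\ref{thm:main}, apart from a lemma that replaces the cables by a scalar conductivity. That lemma is proved in Section 3.

\section{Proof of the main theorem}

We write $r=|x|$ and $\theta=x/r$. Unmarked norms are $L^2$ norms. In this section $C$ denotes absolute constants.

\subsection{Auxiliary lemmas}

The symbol of $M$ is the symmetric matrix $M(\xi)(p,q)=(-\xi\wedge q,\xi\wedge p)$, and $[M,\chi]=-iM(\nabla\chi)$.

\begin{lem}\label{lem:far}
Let $y=\im z>0$. If $w\in L^2$ and $J=(M-z)w\in L^2$ is supported in $\overline\Omega$, then
\begin{equation}\label{eq:far}
\|W(\bar z)^*J\|,\ \|W(z)^*J\|\leq e^{Ry}\sqrt{2y}\,\|w\| .
\end{equation}
For a causal medium, $\|S(z)-I\|\leq2e^{2Ry}$.
\end{lem}

\begin{proof}
Let $\Pi(\theta)$ be the orthogonal projection onto the kernel of $M(\theta)-I$, which is the fibre of $\cH$ at $\theta$. The $\cH$-valued function
\[
\Gamma(k)=W(\bar k)^*J=\frac k{2\pi}\Pi(\theta)\widehat J(k\theta)
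\]
is entire and of exponential type at most $R$. Real $k>0$ and $k<0$ account for the positive and negative eigenspaces of $M(\xi)$. So Plancherel's theorem gives $\Gamma\in L^2(\R;\cH)$ and
\[
\int_\R\frac{\|\Gamma(k)\|^2}{|k-z|^2}\,dk\leq2\pi\|w\|^2 .
\]
By the Paley--Wiener theorem, $e^{iRk}\Gamma$ and $e^{-iRk}\Gamma$ lie in the Hardy spaces of the upper and lower half-planes. Poisson's formula and the Cauchy--Schwarz inequality now give \eqref{eq:far}.

For a causal medium take $w=u^s$, so that $J=(Z-z)u$ and $\im\langle u,J\rangle\leq0$. Then
\[
y\|w\|^2=\im\langle w,J\rangle\leq|\langle W(z)g,J\rangle|\leq e^{Ry}\sqrt{2y}\,\|w\|\,\|g\| .
\]
Hence $\sqrt{2y}\|w\|\leq2e^{Ry}\|g\|$, and \eqref{eq:far} gives the last assertion.
\end{proof}

The next lemma reduces part (i) to finding approximate solutions that vanish on $D$. As in \cite{BL}, dissipation makes the estimate independent of the content.

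\begin{lem}\label{lem:stab}
Let the cloak be $(G;I,I,\sigma)$ with $\sigma\geq\sigma_{\min}>0$, and let the content be passive. Suppose that $\tilde u=(\tilde E,\tilde H)\in H_{loc}(\curl;\R^3)^2$ vanishes near $\overline D$ and equals $W(\omega)g$ outside a compact subset of $\Omega$. Suppose that $\curl\tilde E-i\omega\tilde H$ is supported in a compact set $K\subset G$. Then
\begin{multline*}
\limsup_{y\downarrow0}\|S(\omega+iy)g-g\|\\
\leq\sqrt2\,\big\|\sigma^{-1/2}(\curl\tilde H+i\omega\tilde E-\sigma\tilde E)\big\|_{L^2(G)}+C_*\|\curl\tilde E-i\omega\tilde H\| ,
\end{multline*}
where $C_*$ depends only on $G$, $K$, $\sigma_{\min}$ and upper bounds for $\omega$ and $1/\omega$.
\end{lem}

\begin{proof}
Fix $\chi_0\in C_c^\infty(\Omega;[0,1])$ equal to $1$ near $\overline D$. For $z=\omega+iy$ set
\[
\tilde u_z=\tilde u+(1-\chi_0)(W(z)-W(\omega))g,\qquad F=(F_1,F_2)=(M-Z)\tilde u_z .
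\]
Then $F$ vanishes outside $G$, and $F_2$ is supported in a compact subset of $G$ that does not depend on $y$. As $y\downarrow0$, $F_1$ and $F_2$ converge in $L^2$ to the two residuals in the statement, up to factors $\pm i$.

The exact solution is $\tilde u_z-w$ with $w=(E,H)=(M-Z)^{-1}F$. The operator $W(\bar z)^*(M-z)$ annihilates compactly supported fields. Therefore
\[
S(z)g-g=-iW(\bar z)^*(M-z)\big((1-\chi_0)w\big).
\]
By \eqref{eq:far}, this has norm at most $\sqrt2e^{Ry}X$, where
\[
X^2:=y\|w\|_{L^2(\R^3\backslash D)}^2+\int_G\sigma|E|^2\leq\im\langle Zw,w\rangle\leq|\langle F,w\rangle| .
\]
By linearity we may treat $F_1$ and $F_2$ separately. If $F_2=0$, then $X\leq\|\sigma^{-1/2}F_1\|_{L^2(G)}$.

If $F_1=0$, then $\curl H=(\sigma-iz)E$ and $\curl E=izH+iF_2$ in $G$. Choose a real $\chi\in C_c^\infty(G)$ equal to $1$ on the support of $F_2$. Multiplying the second equation by $\chi^2\overline H$ and integrating by parts gives
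\[
|z|\,\|\chi H\|^2\leq\int\chi^2(\sigma+|z|)|E|^2+\big(2\||\nabla\chi|E\|+\|F_2\|\big)\|\chi H\| .
\]
Thus $\|\chi H\|\leq C_*(X+\|F_2\|)$. Since $X^2\leq\|F_2\|\|\chi H\|$, we get $X\leq C_*\|F_2\|$ after enlarging $C_*$. Apply these bounds separately to the limit of $F$ and to the remainder, and let $y\downarrow0$.
\end{proof}

Given $E$ and $\omega>0$, put $H=(i\omega)^{-1}\curl E$. The current needed to sustain $(E,H)$ in vacuum is
\[
\cJ E:=\curl H+i\omega E=\frac1{i\omega}\big(\curl\curl E-\omega^2E\big).
\]

\begin{lem}\label{lem:cut}
Let $(E_0,H_0)$ solve the free Maxwell equations in $\R^3$ at a frequency $\omega>0$, and let $\rho>0$. There is a smooth field $E$, equal to $0$ for $r\leq5\rho/4$ and to $E_0$ for $r\geq7\rho/4$, such that
\[
\rho\|\cJ E\|+\|E\|_{L^2(B_{2\rho})}\leq C\|(E_0,H_0)\|_{L^2(B_{3\rho})} .
\]
\end{lem}

\begin{proof}
By scaling, let $\rho=1$. Let $\chi$ be smooth, with $\chi=0$ for $r\leq5/4$ and $\chi=1$ for $r\geq7/4$. If $\omega\geq1$, take $E=\chi E_0$ and use $\|\nabla E_0\|_{L^2(B_2)}\leq C\omega\|E_0\|_{L^2(B_3)}$. If $\omega<1$, write $E_0=\nabla p+i\omega A$, where
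\[
p(x)=\int_0^1x\cdot E_0(tx)\,dt,\qquad A(x)=\int_0^1tH_0(tx)\wedge x\,dt ,
\]
and take $E=\nabla(\chi p)+i\omega\chi A$. Then $\cJ E=\curl\curl(\chi A)+i\omega E$. Interior estimates for the Helmholtz equation give the bound.
\end{proof}

We recall the multipole expansion. Let $Y$ be a normalized spherical harmonic of degree $l\geq1$, and put
\[
\lambda^2=l(l+1),\qquad U=\lambda^{-1}\nabla_{\mathbb S^2}Y,\qquad\psi(\xi)=\xi j_l(\xi).
\]
Then $\psi''+\psi=\lambda^2\xi^{-2}\psi$. The \emph{multipoles} are the fields $E_l$ given by
\begin{equation}\label{eq:multi}
rE_l=\psi(\omega r)\,\theta\wedge U\qquad\text{or}\qquad rE_l=\psi'(\omega r)U+\frac{\lambda\psi(\omega r)}{\omega r}Y\theta .
\end{equation}
As $Y$ runs through an orthonormal basis, these are the electric parts of $W(\omega)g$ for an orthogonal basis of $\cH$ with $\|g\|^2=1/2$. Different multipoles are orthogonal on every sphere about the origin. For each multipole, the integral of $|E|^2+|H|^2$ over the sphere of radius $r=\xi/\omega$ is $\psi^2+\psi'^2+\lambda^2\xi^{-2}\psi^2$.

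\begin{lem}\label{lem:bessel}
For all $l\geq1$ and $X>0$,
\begin{equation}\label{eq:mean}
\begin{split}
\frac1X\int_0^X\Big(\psi^2+\psi'^2+\frac{\lambda^2\psi^2}{\xi^2}\Big)d\xi&\leq C\min\Big(1,\frac{X^2}{\lambda^2}\Big),\\
\frac1X\int_0^X\psi^2\,d\xi&\leq C\frac{X^4}{\lambda^4}.
\end{split}
\end{equation}
For $\xi\geq\lambda^2$, the function $\psi(\xi)-\sin(\xi-l\pi/2)$ and its first two derivatives are bounded by $C\lambda^2/\xi$.
\end{lem}

\begin{proof}
The function $\psi'^2+(1-\lambda^2\xi^{-2})\psi^2$ has derivative $2\lambda^2\xi^{-3}\psi^2$ and increases from $0$ to $1$. Hence $X^{-1}\int_0^X\lambda^2\xi^{-2}\psi^2\leq1/2$, and the first mean in \eqref{eq:mean} is at most $2$.

By Poisson's integral, $\psi$ is $\xi^{l+1}/(2l+1)!!$ times an average of $\cos(t\xi)$ over $|t|\leq1$. Also $(2l+1)!!\geq((2l+2)/e)^{l+1}$. So $|\psi|\leq C\xi^2/\lambda^2$ and $|\psi'|\leq C\xi/\lambda$ for $\xi\leq(l+1)/2$. This proves \eqref{eq:mean}.

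For $\xi\geq\lambda^2$ the monotonicity above gives $\psi^2\leq2$. The last assertion follows from the differential equation and the identity
\[
\psi(\xi)=\sin(\xi-l\pi/2)+\int_\xi^\infty\sin(t-\xi)\,\lambda^2t^{-2}\psi(t)\,dt .\qedhere
\]
\end{proof}

\subsection{The ideal cables}

Let $N\geq4$ be even. Fix $0\leq f\in C_c^\infty(1,2)$ with $\int f=1$. For $1\leq k\leq N$ put
\begin{gather*}
\vartheta^2=\frac{\log N}N,\qquad R_k=2^k(2a+\omega_*a^2),\qquad R=4R_N,\\
f_k(r)=\frac{2\vartheta}{R_k}f\Big(\frac r{R_k}\Big),\qquad\tau_k=2\sqrt{R_k^2+4a^2}-2R_k .
\end{gather*}
Note that $\omega\tau_k\leq4\cdot2^{-k}$ for $\omega\leq\omega_*$.

The cable with index $k$ and direction $\theta$ follows the line $t\theta$ for $R_k\leq|t|\leq2R_k$. Between $-R_k\theta$ and $R_k\theta$ it consists of two segments that meet at a point of $\theta^\perp$ of norm $2a$. It stays outside $B_{7a/4}$. The length of cable between $t\theta$ and $t'\theta$ is
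\[
d_k(t,t')=|t-t'|\ \text{ if }tt'>0,\qquad d_k(t,t')=|t-t'|+\tau_k\ \text{ if }tt'<0 .
\]
Let $E_{\tan}$ be the component of $E$ orthogonal to $x$. We define
\begin{equation}\label{eq:Y}
\begin{split}
I_k(t,\theta)&=\frac12\int_\R e^{i\omega d_k(t,t')}f_k(|t'|)\,|t'|\,E_{\tan}(t'\theta)\,dt',\\
(\cY E)(t\theta)&=\frac1{|t|}\sum_{k=1}^Nf_k(|t|)\,I_k(t,\theta).
\end{split}
\end{equation}
This is consistent, because $I_k(-t,-\theta)=I_k(t,\theta)$. Physically, $I_k$ is the current that $E$ induces in a cable with matched ends, and $\cY E$ is the resulting current density in space.

Given $\omega$ and $l$, call the index $k$ \emph{active} if $\omega R_k\geq\lambda^2$. Set
\[
\vartheta_k(r)=\frac12\int_r^\infty f_k,\qquad\alpha_l(r)=\prod_{k\text{ active}}\cos\vartheta_k(r).
\]
Then $0<\alpha_l\leq1$, $\alpha_l=1$ for $r\geq R/2$, and $\alpha_l$ is constant for $r\leq R_1$. The point of the next estimate is that it contains no factor $N$.

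\begin{lem}\label{lem:ideal}
For every multipole and every $0<\omega\leq\omega_*$,
\[
\int_{\R^3}|x|\,\big|\cJ(\alpha_lE_l)-\cY(\alpha_lE_l)\big|^2dx\leq C\vartheta^4 .
\]
\end{lem}

\begin{proof}
Write $\alpha=\alpha_l$ and $\xi_k=\omega R_k$. We show that the shell $R_k<r<2R_k$ contributes at most
\begin{equation}\label{eq:shell}
C\vartheta^4\Big(\min\Big(\frac{\lambda^2}{\xi_k},\frac{\xi_k}{\lambda^2}\Big)+2^{-k}\Big)^2 .
\end{equation}
The integrand vanishes outside these shells, and $\xi_{k+1}=2\xi_k$. So the lemma follows by summation.

By \eqref{eq:multi}, $rE_{l,\tan}=v(\omega r)\Xi(\theta)$, where $(v,\Xi)$ is $(\psi,\theta\wedge U)$ or $(\psi',U)$. We have $\Xi(-\theta)=\varpi\Xi(\theta)$, with $\varpi=(-1)^l$ in the first case and $\varpi=(-1)^{l+1}$ in the second. In the shell, $r\cY(\alpha E_l)=f_k(r)I(r)\Xi$, where
\begin{equation}\label{eq:I}
I(r)=\frac12\int_0^\infty\Big(e^{i\omega|r-r'|}+\varpi e^{i\omega(r+r'+\tau_k)}\Big)f_k(r')\alpha(r')v(\omega r')\,dr' .
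\end{equation}

\emph{Case 1: $k$ is active.} In the shell, $\alpha=A\cos\vartheta_k$ with a constant $A\leq1$. Hence
\[
\alpha'=\tfrac12Af_k\sin\vartheta_k,\qquad|\alpha'|+R_k|\alpha''|\leq C\vartheta^2/R_k .
\]
Put
\[
s(\xi)=\frac{e^{i\xi}-\varpi e^{-i\xi}}{2i},\qquad c(\xi)=s'(\xi)=\frac{e^{i\xi}+\varpi e^{-i\xi}}2 .
\]
By Lemma~\ref{lem:bessel}, after multiplying $E_l$ by a unimodular constant we have $v=s+O(\lambda^2/\xi_k)$ and $v'=c+O(\lambda^2/\xi_k)$ for both kinds of multipoles.

Since $\nabla\cdot E_l=0$ and $(\Delta+\omega^2)E_l=0$,
\[
i\omega\cJ(\alpha E_l)=-\frac{2\alpha'}r\partial_r(rE_l)-\alpha''E_l+\nabla(\alpha'\,\theta\cdot E_l).
\]
The radial component of $rE_l$, and its gradient divided by $\omega$, are $O(\lambda/\xi_k)$ in $L^2(\mathbb S^2)$. Therefore
\begin{equation}\label{eq:Jmain}
r\cJ(\alpha E_l)=2i\alpha'c(\omega r)\,\Xi+O\Big(\frac{\vartheta^2\lambda^2}{R_k\xi_k}\Big)\quad\text{in }L^2(\mathbb S^2).
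\end{equation}

In \eqref{eq:I} replace $v$ by $s$ and $\tau_k$ by $0$. The error is $O(\vartheta(\lambda^2/\xi_k+2^{-k}))$, and what remains is
\[
\varpi e^{i\omega r}\int_0^r(cs)(\omega r')f_k\alpha\,dr'+\varpi c(\omega r)\int_r^\infty e^{i\omega r'}s(\omega r')f_k\alpha\,dr' .
\]
Here $cs=(e^{2i\xi}-e^{-2i\xi})/4i$ and $e^{i\xi}s=(e^{2i\xi}-\varpi)/2i$. The terms containing $e^{\pm2i\xi}$ contribute $O(\vartheta/\xi_k)$, by one integration by parts. The other term is
\[
\frac i2c(\omega r)\int_r^\infty f_k\alpha\,dr'=iA\,c(\omega r)\sin\vartheta_k(r).
\]
Multiplied by $f_k$, it equals $2i\alpha'c(\omega r)$. This cancels the main term of \eqref{eq:Jmain}, and \eqref{eq:shell} follows.

\emph{Case 2: $k$ is not active.} Now $\alpha$ is constant in the shell, so $\cJ(\alpha E_l)=0$ there. It suffices to show that the root mean square of $I$ over $(R_k,2R_k)$ is at most $C\vartheta\xi_k/\lambda^2$.

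Put $q(\xi)=\omega^{-1}f_k(\xi/\omega)$, so that $\xi_k|q|+\xi_k^2|q'|\leq C\vartheta$. Up to bounded factors, $I(r)$ is a sum of three integrals $\int e^{\pm i\xi}qv\,d\xi$, taken over $(0,\omega r)$, $(\omega r,\infty)$ and $(0,\infty)$. If $v=\psi$, we use
\[
e^{\pm i\xi}\psi=\frac{\xi^2}{\lambda^2}\,\frac d{d\xi}\Big(e^{\pm i\xi}(\psi'\mp i\psi)\Big)
\]
and integrate by parts. Each integral is then bounded by $C\vartheta\xi_k/\lambda^2$ times the sum of the value of $|\psi|+|\psi'|$ at $\omega r$ and its mean over $(\xi_k,2\xi_k)$. The first inequality in \eqref{eq:mean} gives the claim.

If $v=\psi'$, one integration by parts reduces each integral to the previous case. The extra terms are bounded by $C\vartheta/\xi_k$ times the sum of $|\psi(\omega r)|$ and the mean of $|\psi|$. By the second inequality in \eqref{eq:mean}, their root mean square is also at most $C\vartheta\xi_k/\lambda^2$.
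\end{proof}

The next lemma shows that thin conductors can produce the nonlocal current $\cY E$. It is proved in Section 3.

\begin{lem}\label{lem:crucial}
Fix $N$, $a$ and $\omega_*$. Let $\omega$ range over $(0,\omega_*]$, and let $(E,H)$ range over a bounded subset of $C^1(\overline\Omega)$, with $\curl E=i\omega H$. There are a compact set $K\subset B_{R/2}\backslash\overline D$ and a constant $C_1$ with the following property.

For every $\epsilon>0$ there are sets $P\subset T\subset K$ with $|T|\leq\epsilon$ and a bounded function $\sigma_r\geq0$ vanishing outside $T$, all independent of $(\omega,E,H)$. For each $(\omega,E,H)$ there are $\tilde E,\tilde H\in H(\curl;\Omega)$, equal to $E,H$ outside $K$, such that
\begin{gather}
\tilde E=0\text{ on }P,\qquad\|\tilde E\|_{L^2(\Omega)}\leq C_1,\qquad\|\tilde E-E\|_{L^2(\Omega\backslash T)}\leq\epsilon,\label{eq:c1}\\
\|\curl\tilde E-i\omega\tilde H\|_{L^2(\Omega)}\leq\epsilon,\label{eq:c2}\\
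\|\curl\tilde H+i\omega\tilde E-\sigma_r\tilde E-(\cJ E-\cY E)\|_{L^2(\Omega\backslash P)}\leq\epsilon .\label{eq:c3}
\end{gather}
For fixed $\epsilon$, the norms $\|\curl\tilde H\|_{L^2(P)}$ are uniformly bounded.
\end{lem}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of part \emph{(i)}]
Put $\eta=\vartheta^2/\sqrt N$, and define a background conductivity by
\[
\sigma_b=\frac1a\ \text{ for }a<r<2a,\qquad\sigma_b=\frac\eta r\ \text{ for }R_1<r<R,
\]
with $\sigma_b=0$ elsewhere.

\emph{Step 1: the approximate field.} Let $0<\omega\leq\omega_*$ and $\|g\|\leq1$. Expand the electric part of $W(\omega)g$ in multipoles, and multiply each multipole by its factor $\alpha_l$. Only the finitely many multipoles with $\lambda^2\leq\omega_*R_N$ can be changed. In $B_{R_1}\supset B_{4a}$ the result agrees with the electric part of an entire solution $(E_0,H_0)$. We modify it in $B_{2a}$ by Lemma~\ref{lem:cut}, with $\rho=a$. Call the resulting field $E$, and put
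\[
F=\cJ E-\cY E-\sigma_bE .
\]
Then $E$ vanishes near $\overline D$ and equals the incident field for $r\geq R/2$. The residual $F$ vanishes wherever $\sigma_b=0$.

By orthogonality on spheres, Lemma~\ref{lem:ideal} and \eqref{eq:mean},
\[
\int_{R_1<r<R}\frac{|F|^2}{\sigma_b}\leq\frac{C\vartheta^4}\eta+2\eta\int_{R_1<r<R}\frac{|E|^2}r\leq C\Big(\frac{\vartheta^4}\eta+\eta N\Big)\leq\frac{C\log N}{\sqrt N}.
\]
By Lemma~\ref{lem:cut} and \eqref{eq:mean},
\[
\int_{a<r<2a}\frac{|F|^2}{\sigma_b}\leq\frac Ca\|(E_0,H_0)\|^2_{L^2(B_{3a})}\leq C\sup_l\,\alpha_l(0)^2\min\Big(1,\frac{\omega^2a^2}{\lambda^2}\Big).
\]
If $\lambda^2\leq\omega R_{N/2}$, then at least $N/2$ indices are active, so
\[
\alpha_l(0)^2\leq(\cos\vartheta)^N\leq e^{-N\vartheta^2/2}=N^{-1/2}.
\]
Otherwise $\omega^2a^2/\lambda^2\leq\omega a^2/R_{N/2}\leq2^{-N/2}$. We can therefore fix an even $N\leq C\delta^{-5}$ such that
\begin{equation}\label{eq:half}
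\sqrt2\,\|\sigma_b^{-1/2}F\|_{L^2(\{\sigma_b>0\})}\leq\delta/2
\end{equation}
for all $\omega$ and $g$. The radius $R=4R_N$ then satisfies the stated bound.

\emph{Step 2: very low frequencies.} Let $\sigma$ be any bounded conductivity with a positive lower bound on $G$ such that
\begin{equation}\label{eq:outer}
\sigma_b\leq\sigma\leq\sigma_b+1\qquad\text{for }R/2<r<R .
\end{equation}
Apply Lemma~\ref{lem:cut} with $\rho=R/2$ to the incident field, which is pointwise $O(\omega)$. Use the resulting field and its associated magnetic field in Lemma~\ref{lem:stab}. The second residual is zero, and the first is supported in $R/2\leq r\leq R$. Hence $\cV(\omega)\leq C'\omega$, where $C'$ depends only on $R$ and $\eta$. Fix $0<\omega_0<\omega_*$ with $C'\omega_0\leq\delta$.

\emph{Step 3: the conductivity.} For $\omega_0\leq\omega\leq\omega_*$ and $\|g\|\leq1$, the fields $E$ of Step 1 and $H=(i\omega)^{-1}\curl E$ are bounded in $C^1(\overline\Omega)$. Apply Lemma~\ref{lem:crucial} to this family. With constants $0<\sigma_{\min}\leq1$ and $\kappa>0$, set
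\[
\sigma=\sigma_{\min}+\sigma_b\mathbf 1_{G\backslash T}+\sigma_r+\kappa\mathbf 1_P\qquad\text{in }G .
\]
This satisfies \eqref{eq:outer}. Consider the residual $\curl\tilde H+i\omega\tilde E-\sigma\tilde E$. On $P$ it equals $\curl\tilde H$. On $G\backslash P$ it equals $\mathbf 1_{G\backslash T}F-\sigma_{\min}\tilde E$, up to an error $O(\sqrt\epsilon)$ in $L^2$. This follows from \eqref{eq:c1}, \eqref{eq:c3}, $|T|\leq\epsilon$ and the uniform boundedness of $\cJ E-\cY E$. Lemma~\ref{lem:stab}, \eqref{eq:c2} and \eqref{eq:half} now give
\[
\cV(\omega)\leq\frac\delta2+C_1\sqrt{2\sigma_{\min}}+C_2(\sigma_{\min})\sqrt\epsilon+C_3(\epsilon)\kappa^{-1/2}.
\]
The constants do not depend on $\kappa$, on $\omega\in[\omega_0,\omega_*]$ or on the content. Choose $\sigma_{\min}$ small, then $\epsilon$ small, and then $\kappa$ large.
\end{proof}

\begin{proof}[Proof of part \emph{(ii)}]
Suppose the assertion fails. After scaling, there is a sequence of such cloaks with $R=1$, $a<1$ and $\omega_*a^2\to\infty$. All limits below are taken along this sequence. Fix $y_0>0$ with $e^{2y_0}\delta<1$.

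\emph{Step 1: a test beam.} Fix $\theta_0\in\mathbb S^2$ and put $\gamma=a/20$. Choose a smooth $g_0\in\cH$ supported in $|\theta-\theta_0|\leq\gamma$, with $\|g_0\|=1$ and $\|g_0\|_{H^1}\leq C/a$. Choose integers $L$ with $La\to\infty$ and $L^2/\omega_*\to0$. The projection $g$ of $g_0$ onto the multipoles of degree at most $L$ satisfies $\|g-g_0\|\to0$.

Splitting the Bessel functions into Hankel functions gives $W(z)g=u^+(z)+u^-(z)$. Both terms solve the free equations for $r>0$. Each is $e^{\pm izr}$ times a polynomial in $1/r$, and for $|z|r\geq L^2$,
\begin{equation}\label{eq:hankel}
u^\pm(z)=\pm\frac{e^{\pm izr}}{ir}\Big(g(\pm\theta)+O\Big(\frac{L^2}{|z|r}\Big)\Big)\quad\text{in }L^2(\mathbb S^2).
\end{equation}
Fix a smooth radial $\chi$ with $\chi=1$ for $r\leq1$ and $\chi=0$ for $r\geq2$. We claim that
\begin{equation}\label{eq:Sform}
\langle S(z)g,g\rangle=i\big\langle(M-Z)^{-1}[M,\chi]u^-(z),\,[M,\chi]u^+(\bar z)\big\rangle .
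\end{equation}
Indeed, $(M-Z)^{-1}[M,\chi]u^-=u-(1-\chi)u^-$, which equals $u^++u^s+\chi u^-$ for $r>1$. If $p$ and $q$ solve the free equations in $r>1$ at the frequencies $z$ and $\bar z$, then
\[
B(p,q)=\int_{|x|=r}M(\theta)p\cdot\bar q
\]
does not depend on $r$. The form of $u^\pm$ gives $B(u^-(z),u^+(\bar z))=0$ and $B(u^+(z),u^+(\bar z))=\|g\|^2$. Both $u^s$ and $u^-(\bar z)$ are square integrable at infinity, so $B(u^s,u^-(\bar z))=0$. Green's formula in $B_r$ and \eqref{eq:S} then give
\[
B(u^s,u^+(\bar z))=B(u^s,W(\bar z)g)=\langle(S(z)-I)g,g\rangle .
\]
Since $[M,\chi]=-i\chi'M(\theta)$ and $\int\chi'\,dr=-1$, we obtain \eqref{eq:Sform}.

Define $\Phi(z)$ by the right side of \eqref{eq:Sform}, with $u^\pm(z)$ replaced by
\[
u_0^\pm(z)=\pm(ir)^{-1}e^{\pm izr}g_0(\pm\theta).
\]
Then $\Phi$ is holomorphic for $\im z>0$. Let $\Lambda$ be the segment $\im z=y_0$, $0.6\,\omega_*\leq\re z\leq0.9\,\omega_*$. On $\Lambda$ we have $\|(M-Z)^{-1}\|\leq1/y_0$, so \eqref{eq:hankel} gives $\Phi=\langle Sg,g\rangle+o(1)$ uniformly.

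By Lemma~\ref{lem:far}, the function $e^{2iz}\langle(S(z)-I)g,g\rangle$ is bounded by $2$. Its boundary values have modulus at most $\delta$ almost everywhere on $[\omega_*/2,\omega_*]$. By Poisson's formula, its modulus on $\Lambda$ is at most $\delta+o(1)$. Hence
\begin{equation}\label{eq:Phi1}
\re\Phi\geq1-e^{2y_0}\delta-o(1)\qquad\text{on }\Lambda .
\end{equation}

\emph{Step 2: the delay.} Measure the length of paths with weight $2$ in $D$ and weight $1$ outside $D$. Let $d$ be the resulting distance, and put
\[
\varphi(x)=\min\big(d(x,-3\theta_0)-3,\,10\big).
\]
Let $1\leq r\leq2$ and $|\theta-\theta_0|\leq\gamma$. The segment from $-3\theta_0$ to $-r\theta$ avoids $D$, and its length gives
\[
\varphi(-r\theta)\leq-r+3\gamma^2 .
\]
Next consider a path from $-3\theta_0$ to $r\theta$. If it meets $B_{a/2}$, its weighted length exceeds its Euclidean length by at least $a$. Otherwise it crosses the plane $\theta_0^\perp$ at a distance at least $a/2$ from the origin. In both cases its weighted length is at least $3+r\theta\cdot\theta_0+a^2/25$. Thus
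\[
\varphi(r\theta)\geq r-\gamma^2+a^2/25 .
\]

We now use the argument of Combes and Thomas \cite{CT}. Let $y=\im z$. Causality and the choice of content give $\pm yM(\nabla\varphi)\leq\im Z$ pointwise. For $0\leq\kappa<y$,
\[
\im\langle Mw,e^{2\kappa\varphi}w\rangle=\kappa\langle M(\nabla\varphi)w,e^{2\kappa\varphi}w\rangle .
\]
It follows that $(y-\kappa)\|e^{\kappa\varphi}w\|\leq\|e^{\kappa\varphi}(M-Z)w\|$. Take $\kappa=y-y_0$, and use the two bounds on $\varphi$ on the supports of $[M,\chi]u_0^\pm$. Since $4\gamma^2=a^2/100$, we get
\[
|\Phi(z)|\leq C(y_0)\,e^{-(y-y_0)a^2/50}\qquad\text{for }y\geq y_0 .
\]
Deforming $\Lambda$ into two vertical rays shows that $\int_\Lambda\Phi\,dz=O(a^{-2})=o(\omega_*)$. This contradicts \eqref{eq:Phi1}.
\end{proof}

\section{Proof of Lemma~\ref{lem:crucial}}

The set $P$ will consist of antennas and thin coaxial cables. We treat these in two propositions and then assemble the circuit. All constructions and estimates are uniform over the given family $(\omega,E,H)$. Constants may now depend on this family and on the choices already made. We fix a smooth function $m$ with $m=0$ on $(-\infty,1/4]$ and $m=1$ on $[1/2,\infty)$.

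About an oriented line with unit tangent $e$ we use the axial coordinate $t$, the transverse coordinate $x'$ and $\rho=|x'|$. We put
\[
\mathbf e=\frac{x'}{2\pi\rho^2},\qquad\mathbf h=e\wedge\mathbf e .
\]
Thus $\mathbf h$ is the magnetic field of a unit current along the line.

\emph{Antennas.} Fix finitely many disjoint closed cubes in $B_{R/2}\backslash\overline D$, with sides parallel to the coordinate axes, and a small $h>0$. For $i=1,2,3$ take the lines parallel to the $i$th axis whose other two coordinates lie in $h(\mathbb Z+i/4)$. Any two of all these lines are at distance at least $h/4$.

The \emph{gaps} are the points of these lines that lie in a cube and have $t\in h^2\mathbb Z$. For each line and each cube that it meets, the \emph{chain} is the set $\{\rho<\dist(t,h^2\mathbb Z)\}$, where $t$ runs from $h^2$ before the first gap in the cube to $h^2$ after the last. It is a row of open double cones whose tips meet at the gaps. The union $P_0$ of the chains has volume $O(h^2)$. For a gap $x_p$ on a line of direction $e_p$, put
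\[
V_p=\int_{|t|<h^2/2}E(x_p+te_p)\cdot e_p\,dt .
\]

\begin{prop}\label{prop:ant}
Let $j$ be bounded in $C^1$, uniformly in $h$, and supported in a fixed compact subset of the interior of the cubes. Let $I_p=h^2j(x_p)\cdot e_p+O(h^4)$, with $I_p=0$ at the gaps outside that compact set. Given $\epsilon>0$, for all small $h$ there are fields $E',H'$, supported within distance $h$ of the cubes, with the following properties.

\emph{(a)} $E+E'=0$ on $P_0$, and
\[
\|E'\|+\|\curl E'\|+\|H'\|+\|\curl H'+j\|_{L^2(\Omega\backslash P_0)}\leq\epsilon .
\]

\emph{(b)} Away from the gaps, $E'$ is locally bounded and $H'$ is locally Lipschitz. Near $x_p$, taken as the origin, $E+E'=-V_p\nabla\big(m(-t/\rho)\big)$, and $H'-I_p\,m(\rho/|t|)\mathbf h$ is Lipschitz.
\end{prop}

\begin{proof}
We define the contribution of one chain, and then sum over the chains.

Let $\chi$ be a cutoff equal to $1$ within distance $2h^2$ of the axial segment of the chain, supported within distance $3h^2$ of it, and with $|\nabla\chi|\leq Ch^{-2}$. Put
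\[
\Psi(t,x')=\int^tE(t',0)\cdot e\,dt'+x'\cdot E(t,0).
\]
Then $\nabla\Psi-E=O(h^2)$ on the support of $\chi$. Let $t_p$ be the axial coordinates of the gaps, and put
\[
\tilde\Psi=\text{const}-\sum_pV_p\,m\Big(\frac{t_p-t}{\min(\rho,h^2)}\Big).
\]
This function is constant on each double cone. By the definition of $V_p$, we can choose the constant so that $\tilde\Psi=\Psi$ at the centre of every double cone. On the support of $\chi$ we then have
\[
\tilde\Psi-\Psi=O(h^2),\qquad|\nabla\tilde\Psi|\leq\frac{Ch^2}{\min_p|x-x_p|}.
\]
Define
\[
E'=\chi(\nabla\Psi-E)+\nabla\big(\chi(\tilde\Psi-\Psi)\big).
\]
Where $\chi=1$ we have $E+E'=\nabla\tilde\Psi$. The field $\curl E'=\nabla\chi\wedge(\nabla\Psi-E)-\chi\curl E$ is bounded. So each chain contributes $O(h^4)$ to $\|E'\|^2+\|\curl E'\|^2$. There are $O(h^{-2})$ chains, and the supports are disjoint.

For $H'$, let $Q=(-\frac12,\frac12)^2$. Choose $\zeta\in C_c^\infty(Q\backslash\{0\})$ with $\int\zeta=1$ and with $\|\zeta-1\|_{L^2(Q)}$ small. There is a planar field $\Theta$, compactly supported in $Q$ and equal to $\mathbf h$ near $0$, which is smooth and has scalar curl $-\zeta$ in $Q\backslash\{0\}$. To obtain it, cut off $\mathbf h$. The curl is then correct up to a function in $C_c^\infty(Q\backslash\{0\})$ with integral zero, and such a function is the curl of a smooth field compactly supported in $Q\backslash\{0\}$.

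Choose a smooth function $I(t)$ that equals $I_p$ near $t_p$, vanishes near and beyond the ends of the chain, and satisfies
\[
I(t)=h^2j(t,0)\cdot e+O(h^4),\qquad I'(t)=O(h^2).
\]
Put
\[
H'=I(t)\,h^{-1}\Theta(x'/h)\;m\Big(\frac\rho{\dist(t,h^2\mathbb Z)}\Big).
\]
The supports are disjoint for parallel chains. Since $|H'|\leq Ch^2/\rho$, the sum over all chains has $\|H'\|^2=O(h^2\log(1/h))$. Outside the chain the last factor is $1$, and
\[
\curl H'=-h^{-2}I(t)\zeta(x'/h)\,e+I'(t)\,h^{-1}e\wedge\Theta(x'/h).
\]
The last term obeys the same $L^2$ bound as $H'$. The sum of the first terms over all chains differs from $-j$ by at most $C\|\zeta-1\|_{L^2(Q)}+O(h)$ in $L^2$. Choose $\zeta$ first and then $h$.
\end{proof}

\emph{Cables.} A \emph{circuit} is a finite graph with straight edges, embedded in $B_{R/2}\backslash\overline D$, that meets $\overline{P_0}$ only at the gaps. Each gap is a vertex with exactly one edge, and this edge is perpendicular to the chain. Each edge has a constant conductivity $\gamma\geq0$ and two conductors, called the \emph{core} and the \emph{sheath}.

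At each vertex, the conductors of the incident edges are partitioned into \emph{groups}. The members of a group are to be joined together. At a gap, one group consists of the core and the cone in $t<t_p$. The other consists of the sheath and the cone in $t>t_p$.

A \emph{state} assigns to each edge two $C^1$ functions $V,I$ of arclength. The core carries the current $I$ in the direction of increasing arclength, and the sheath carries $-I$. We require Kirchhoff's laws at each vertex:
\begin{itemize}
\item the groups have potentials such that $V$ is the potential of the core minus that of the sheath;
\item the currents leaving each group add up to zero.
\end{itemize}
At a gap, with arclength measured from the gap, we require $(V,I)=(V_p,I_p)$. The \emph{energy} $\mathcal E$ and the \emph{defect} $\mathcal D$ of the state are given by
\[
\mathcal E=\sum_{\text{edges}}\int|V|^2+|I|^2,\qquad\mathcal D^2=\sum_{\text{edges}}\int|V'-i\omega I|^2+|I'-(i\omega-\gamma)V|^2 .
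\]

\begin{prop}\label{prop:cable}
In the setting of Proposition~\ref{prop:ant}, fix $h$ and a circuit. Suppose that each member of the family is given a state, and that these states are bounded in $C^1$. Then there are $P\subset T$, $\sigma_r$ and $\tilde E,\tilde H\in H(\curl;\Omega)$ as follows.

The sets $P,T$ and the bounded function $\sigma_r\geq0$ are common to the family, $\sigma_r=0$ outside $T$, and $|T\backslash P_0|\leq\epsilon$. We have $\tilde E=0$ on $P$, and
\[
\|\tilde E\|_{L^2(\Omega)}\leq\|E\|_{L^2(\Omega)}+\sqrt{\mathcal E}+C\epsilon,\qquad\|\tilde E-E\|_{L^2(\Omega\backslash T)}\leq C\epsilon .
\]
The estimates \eqref{eq:c2} and \eqref{eq:c3} hold with $j$ in place of $\cY E$ and with $\mathcal D+C\epsilon$ on the right. Here $C$ depends only on $\omega_*$. The norms $\|\curl\tilde H\|_{L^2(P)}$ are uniformly bounded. Outside an arbitrarily small neighbourhood of the circuit, $(\tilde E,\tilde H)=(E+E',H+H')$ and $T=P_0$.
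\end{prop}

\begin{proof}
After a reparametrization that changes $\mathcal E$ and $\mathcal D$ arbitrarily little, we may assume that $V$ and $I$ are constant near the ends of each edge. At each vertex we choose the potentials as linear functions of the voltages.

\emph{Step 1: making room.} For each vertex $x_0$ we choose a function $\Psi_{x_0}$, homogeneous of degree $0$ about $x_0$ and smooth away from $x_0$. On a narrow cone about each incident edge, it is to equal the potential of the sheath of that edge. At a gap we take $\Psi_{x_0}=V_p\,m(-t/\rho)$, so that the two groups have potentials $V_p$ and $0$.

We modify $E+E'$ in three ways.
\begin{enumerate}
\item Multiply it by a cutoff that vanishes near the vertices other than the gaps.
\item At each such vertex add $-\nabla(\chi\Psi_{x_0})$, where $\chi$ is a cutoff equal to $1$ near $x_0$. If $\chi$ is scaled to a ball of radius $s$, this term has norm $O(\sqrt s)$. Its curl is zero.
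\item The field now vanishes around the edges close to their ends. Multiply it by a cutoff that vanishes near the remaining compact part of each edge and equals $1$ near the vertices.
\end{enumerate}
Points and segments have zero $H^1$ capacity in $\R^3$, and the fields are bounded where the cutoffs in (1) and (3) act. So the total change can be made arbitrarily small in $H(\curl)$. The resulting field $E''$ vanishes on $P_0$ and in a neighbourhood of each open edge. It equals $-\nabla\Psi_{x_0}$ near each vertex $x_0$.

\emph{Step 2: the edges.} Let $\nu>0$ be small. About each edge, the core is $\rho<e^{-2\pi}\nu$ and the sheath is $\nu<\rho<2\nu$. Let $A$ be the annular region between them. The integral of $|\mathbf e|$ along a radial segment across $A$ is $1$, and so is the integral of $|\mathbf e|^2$ over a cross-section of $A$. In particular, $\mathbf 1_A\mathbf e=-\nabla\phi$, where $\phi$ is Lipschitz, equals $1$ on the core and vanishes for $\rho\geq\nu$.

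Let $0\leq m_1\leq1$ be smooth, equal to $1$ near $[e^{-2\pi},1]$ and supported in a slightly larger interval. Outside balls of radius $O(\nu)$ about the vertices, put
\begin{equation}\label{eq:TEM}
\tilde E=E''+\sum_{\text{edges}}V(t)\mathbf 1_A\mathbf e,\qquad\tilde H=H+H'+\sum_{\text{edges}}I(t)m_1(\rho/\nu)\mathbf h ,
\end{equation}
and $\sigma_r=\sum\gamma\mathbf 1_A$. Inside the balls put $\sigma_r=0$. For small $\nu$, the field $E''$ vanishes on the cables outside these balls.

The terms added in \eqref{eq:TEM} contribute $(V'-i\omega I)\mathbf h$ to $\curl\tilde E-i\omega\tilde H$ in $A$. In the conductors they contribute $-i\omega Im_1\mathbf h$, whose norm is independent of $\nu$ and is small by the choice of $m_1$. To $\curl\tilde H+i\omega\tilde E-\sigma_r\tilde E$ they contribute $-(I'-(i\omega-\gamma)V)\mathbf e$ in $A$, and nothing outside the cable. So, apart from small terms, their contributions to \eqref{eq:c2} and \eqref{eq:c3} are at most $\mathcal D$. Their contribution to $\|\tilde E\|$ is at most $\sqrt{\mathcal E}$.

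\emph{Step 3: the vertices.} Put a vertex at the origin and rescale to $\nu=1$. The cables become half-infinite cylinders, with constant $V$ and $I$. At a gap there are also two infinite cones. Truncate all these conductors at a distance $s_0$ from the origin so large that their closures are disjoint. Inside $B_{2s_0}$, join the members of each group by thin open tubes. In three dimensions this can be done so that the groups become connected open sets with disjoint closures. Let $\chi$ be smooth, with $\chi=0$ near $\overline B_{2s_0}$ and $\chi=1$ outside $B_{3s_0}$.

Let $\Psi_1$ be a smooth function equal on each group to the potential of that group. The function
\[
\Psi=\chi\Big(\Psi_{x_0}+\sum_{\text{edges}}V\phi\Big)+(1-\chi)\Psi_1
\]
is Lipschitz. By the voltage law it is constant on each group.

Let $H_\infty$ be the sum of the fields $Im_1\mathbf h$ of the incident edges. At a gap, add the field $I_p\,m(\rho/|t|)\mathbf h$ of the chain. Then $\chi\curl H_\infty$ is smooth and supported in the groups. Its divergence has compact support. The integral of this divergence over a group is the total current leaving the group, which is zero.

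On a connected open set, a test function with integral zero is the divergence of a test field. Hence there is a smooth divergence-free field $J$, supported in the groups, that equals $\curl H_\infty$ outside a compact set. The field $J-\curl(\chi H_\infty)$ is smooth, divergence-free and compactly supported in $\R^3$. It is therefore $\curl H_1$ for some $H_1\in C_c^\infty(\R^3)$. Thus $H_2=\chi H_\infty+H_1$ is smooth, is curl-free outside the groups, and equals $H_\infty$ outside a compact set.

We now scale back. Take the balls about the vertices to have radius $s_1\nu$, with $s_1\geq3s_0$ so large that $H_2=H_\infty$ near $\partial B_{s_1}$ and beyond. In each ball put $\tilde E=-\nabla(\Psi(x/\nu))$. In $\tilde H$, replace the part $\nu^{-1}H_\infty(x/\nu)$ by $\nu^{-1}H_2(x/\nu)$. The rest of $\tilde H$ is Lipschitz there, by Proposition~\ref{prop:ant}(b), and it does not depend on $\nu$.

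These fields match \eqref{eq:TEM} and belong to $H(\curl)$. In the balls their $L^2$ norms are $O(\sqrt\nu)$, the field $\tilde E$ is curl-free, and $\curl\tilde H$ is bounded outside the groups uniformly in $\nu$. So the balls contribute $o(1)$ to all the estimates as $\nu\to0$.

Let $P$ consist of the chains, cores and sheaths outside the balls, together with the scaled groups inside them. Let $T$ be the union of the chains, the cables and the balls. Finally, choose $\nu$ small. The vertex fields can be taken linear in the finitely many voltages and currents. This gives the uniform bound on $\|\curl\tilde H\|_{L^2(P)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crucial}]
Let $K=\{3a/2\leq r\leq R'\}$, where $R'<R/2$ is chosen so that $f_N$ is supported in $r<R'$.

\emph{Step 1: finitely many cables.} Let $\ell>0$ be small. Divide a hemisphere into cells $\Sigma$ of diameter at most $\ell$. For each cell choose $\theta_\Sigma\in\Sigma$ and a real orthonormal basis of $\theta_\Sigma^\perp$. A \emph{trunk} is a triple $c=(k,\Sigma,e)$, where $e$ is one of the two basis vectors.

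Divide $R_k<|t|<2R_k$ into intervals of length at most $\ell$. Keep those on which $f_k(|t|)$ does not vanish identically, and let $t_n$ be their midpoints. Put
\[
\phi_{c,n}(t\theta)=|\Sigma|^{-1/2}|t|^{-1}f_k(|t|)\,e
\]
for $\theta\in\Sigma$ and $t$ in the $n$th interval, and $\phi_{c,n}=0$ elsewhere. Each $\phi_{c,n}$ is supported in a cell of space of diameter $O(\ell)$. These cells are disjoint, and each carries two of the functions. By \eqref{eq:Y} and the $C^1$ bound on $E$,
\begin{equation}\label{eq:lump}
\cY E=\frac12\sum_c\sum_{n,n'}e^{i\omega d_k(t_n,t_{n'})}\phi_{c,n}\int E\cdot\phi_{c,n'}+O(\ell)\quad\text{in }L^2 .
\end{equation}
We approximate each $\phi_{c,n}$ in $L^2$ by a real smooth field supported in the interiors of finitely many disjoint closed cubes inside its cell. We use the same cubes for the two fields of a cell. The approximation is taken so close that \eqref{eq:lump} still holds, and that
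\begin{equation}\label{eq:emf}
\sum_n\Big|\int E\cdot\phi_{c,n}\Big|\leq C|\Sigma|^{1/2}
\end{equation}
with $C$ independent of $\ell$.

Place chains in these cubes. Choose rational numbers
\[
\beta_{c,n,p}=h^2\phi_{c,n}(x_p)\cdot e_p+O(h^4),
\]
equal to zero when $\phi_{c,n}(x_p)=0$. Each gap represents a box of volume $h^4$, and $V_p=h^2E(x_p)\cdot e_p+O(h^4)$. Hence
\[
v_{c,n}:=\sum_p\beta_{c,n,p}V_p\longrightarrow\int E\cdot\phi_{c,n}\qquad(h\to0).
\]

\emph{Step 2: the circuit and its state.} We use two kinds of junction. In their laws, currents are measured away from the vertex.
\begin{itemize}
\item A \emph{parallel} junction has two groups, each containing one conductor of every incident edge. The numbers $\pm V$ are all equal, and the numbers $\pm I$ add up to zero.
\item A \emph{series} junction joins one conductor of each edge to one conductor of the next edge, in cyclic order. The numbers $\pm I$ are all equal, and the numbers $\pm V$ add up to zero.
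\end{itemize}
Each edge has one sign at each junction, and we can choose it by exchanging the roles of core and sheath. A corner of a polygonal cable is a parallel junction of two edges. Unless stated otherwise, $\gamma=0$.

Lay a cable for the trunk $c$ along the path with index $k$ and direction $\theta_\Sigma$ described in Section 2.2. Insert a series junction near each point $t_n\theta_\Sigma$, at the arclength $s_n$. On the trunk put
\[
I_c(s)=\frac12\sum_ne^{i\omega|s-s_n|}v_{c,n},\qquad V_c(s)=\frac12\sum_n\operatorname{sgn}(s-s_n)e^{i\omega|s-s_n|}v_{c,n}.
\]
This has zero defect. At $s_n$ the current is continuous and the voltage jumps by $v_{c,n}$.

Just beyond the first and last junctions, the outward current equals the voltage. We end the trunk there by an open-ended cable of small length $b$ with $\gamma=1/b$. On this cable $V$ is constant, and the outward current falls linearly from $V$ to $0$. Its energy and squared defect are $O(b)$.

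From each gap $x_p$ run a \emph{feed} cable to a parallel junction $A_p$ near the point $t_n\theta_\Sigma$ of its cell. Give it the constant state $(V_p,I_p)$, where
\[
I_p=\sum_{c,n}\beta_{c,n,p}I_c(s_n).
\]

It remains to connect the feeds to the trunks. Fix $(c,n)$, and abbreviate $I=I_c(s_n)$ and $v=v_{c,n}$. Write $\beta_{c,n,p}=n_p/q$ with integers $n_p$ and $q\geq1$. Introduce a series junction $B$ and a parallel junction $A'$, and add the following cables with constant states:
\begin{itemize}
\item $|n_p|$ cables from each $A_p$ to $B$, with state $(V_p,\operatorname{sgn}(n_p)I/q)$;
\item $q$ cables from $B$ to $A'$, with state $(v,I/q)$;
\item one cable from $A'$ to the junction at $s_n$, with state $(v,I)$.
\end{itemize}
At $B$ use the sign $-\operatorname{sgn}(n_p)$ for the cables of the first kind and $+$ for those of the second. The voltage law at $B$ is then $qv=\sum n_pV_p$, which holds. At $s_n$ use the sign $+$ for the outgoing part of the trunk and $-$ for the other two edges. The voltage law there is $V_c(s_n+)-V_c(s_n-)=v$, which also holds. The current laws at these two junctions are immediate. So are the laws at $A_p$ and $A'$, where all signs are $+$.

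\emph{Step 3: the embedding.} We may assume that no segment of a trunk path is parallel to a coordinate axis. The chains lie in disjoint convex cylinders of radius $h^2$, at mutual distances at least $h/8$. A trunk path meets $O(1/h)$ of these cylinders, and it can bypass each at an extra length $O(h^2)$. So the trunks can avoid the chains, with
\[
|s_n-s_{n'}|\longrightarrow d_k(t_n,t_{n'})\qquad(h\to0).
\]
Bypassing the cylinders multiplies the length of any segment by at most an absolute constant. So the feeds can be given length $O(\ell)$.

All junctions belonging to one cell are placed in a ball of radius $b$ disjoint from the chains, and the cables between them have length $O(b)$. Finally, an arbitrarily small perturbation puts the polygonal cables in general position, so that they meet only at the prescribed vertices.

\emph{Step 4: conclusion.} Put $j=\sum_{c,n}\phi_{c,n}I_c(s_n)$. Then $j$ and the numbers $I_p$ satisfy the hypotheses of Proposition~\ref{prop:ant}. By \eqref{eq:lump}, $\|j-\cY E\|\leq C\ell$ for small $h$.

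By \eqref{eq:emf}, the total energy of the trunks is bounded independently of $\ell$, for small $h$. The same is true of $\sum_p(|V_p|^2+|I_p|^2)$, because this is, up to $o(1)$, a Riemann sum for the integral of $|E|^2+|j|^2$ over the cubes. So the feeds have energy and squared defect $O(\ell)$. For fixed $\ell$ and $h$, the remaining cables have energy and squared defect $O(b)$.

Choose $\ell$, then $h$, and then $b$ sufficiently small. Then $\mathcal E$ is bounded by a fixed constant, while $\mathcal D$, $|P_0|$ and $\|j-\cY E\|$ are as small as we wish. The cubes and the circuit lie in the interior of $K$. Propositions~\ref{prop:ant} and \ref{prop:cable}, applied with a sufficiently small tolerance, give the lemma.
\end{proof}

\end{document}
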